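\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\per{\mathrm{per}}
\def\cost{\mathrm{cost}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title{On plane rotators, crossing paths, and the free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spin field of the critical XY model on $\Z^3$ does not converge to the Gaussian free field under any normalization. We also prove that the critical two-point function is $o(1/|x|)$, so the infrared bound is not sharp. Both results come from a theorem valid for all ferromagnetic couplings on $\Z^d$: if the two-point function is regularly varying with exponent smaller than $d/2$, then the central limit theorem fails for the magnetization. No small parameter is involved.
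\end{abstract}

\section{Introduction}

Is a three-dimensional magnet at its critical temperature described by a free field? Physicists have answered no since the work of Wilson and Fisher \cite{WF}. Aizenman \cite{A} and Fr\"ohlich \cite{F} showed that scaling limits are Gaussian above four dimensions, and Aizenman and Duminil-Copin \cite{ADC} extended this to the four-dimensional Ising model. Slade \cite{Sl} obtained non-mean-field exponents for weakly coupled long-range models just below their upper critical dimension. For the Ising model on $\Z^3$, Duminil-Copin and Panis \cite{DCP} proved that the bubble diagram diverges. Strict infrared decay and non-Gaussianity for that model have just been announced in \cite{Wa,Xu}, two preprints that we know only from the bibliography of \cite{U}.

We consider the simplest magnet with a continuous symmetry, the XY or plane rotator model, whose spins $\sigma_x$ are complex numbers of modulus one. In three dimensions it is the standard model of the superfluid transition of helium. Precise definitions are in Section~\ref{sec:model}. Let
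\[
G(x)=\av{\sigma_0\bar\sigma_x},\qquad \Phi_L(f)=\sum_x f(x/L)\,\sigma_x\quad(L\in[1,\infty)).
\]
At criticality one expects $G(x)\approx|x|^{-1-\eta}$ with $\eta\approx0.038$ \cite{H}, whereas the free field has $\eta=0$. To our knowledge, the best upper bound so far was the infrared bound $G(x)\le C/|x|$ of Fr\"ohlich, Simon and Spencer \cite{FSS}, and convergence to the free field had not been excluded. Our first result excludes it.

\begin{theorem}\label{thm:gff}
Consider the nearest neighbor XY model on $\Z^3$ at any $\beta>0$, and let $0<p<\frac32$. There are no numbers $a_L>0$ such that, for every real $f\in C_c^\infty(\R^3)$, the variable $\Phi_L(f)/a_L$ converges in law as $L\to\infty$ to a centered complex Gaussian variable of variance $\iint f(x)f(y)|x-y|^{-p}\,dx\,dy$.
\end{theorem}

The Gaussian free field is the case $p=1$. Our next result shows that the interaction is already visible in the two-point function. Let $\beta_c=\sup\{\beta:\sum_xG(x)<\infty\}$.

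\begin{theorem}\label{thm:ir}
For the nearest neighbor XY model on $\Z^3$ at $\beta_c$,
\[
\lim_{|x|\to\infty}|x|\,G(x)=0 .
\]
Moreover, there is no slowly varying function $\ell$ with $G(x)\sim\ell(|x|)/|x|$.
\end{theorem}

In particular, if $G(x)\sim\ell(|x|)|x|^{-1-\eta}$ with $\ell$ slowly varying, then $\eta>0$. Both theorems are deduced from a criterion that needs neither reflection positivity nor finite range.

\begin{theorem}\label{thm:main}
Consider an XY model on $\Z^d$ with summable, translation invariant, ferromagnetic couplings. Assume that $G(x)\asymp g(|x|)$, where $g$ is regularly varying with index $-p$ and $0<p<d/2$. Let $f\ge0$ be continuous, compactly supported and not identically zero. Then $\Phi_L(f)/\av{|\Phi_L(f)|^2}^{1/2}$ does not converge in law to a Gaussian variable.
\end{theorem}

The value $p=d/2$ is the threshold above which the tree diagram bounds of \cite{A,F} give Gaussian limits. We do not prove that a scaling limit exists, and we obtain no rate in Theorem~\ref{thm:ir}. Nor do we exclude Gaussian limits on $\Z^3$ with $\eta\ge\frac12$, far from the expected value.

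\subsection{A few words about the proofs}

Two independent currents of the XY model form a multigraph. Pairing the edges at each vertex decomposes it into paths and loops. We do this twice, independently, with four marked endpoints. The fourth cumulant is then the weight of the event that the two decompositions pair the endpoints differently. If the two paths of the first decomposition share a vertex, they can be reconnected there, so it suffices to show that they often meet. As in the work on the Ising model since \cite{A}, this suggests a second moment argument.

The difficulty is that the weight of a meeting at $v$ is a correlation function containing $\bar\sigma_v^4$. Even if the scaling limit is Gaussian, small corrections from all scales multiply, and this weight is known only up to a factor $L^{o(1)}$. The second moment must therefore contain the square of exactly the same unknown factor.

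We arrange this by using the second decomposition to weight each meeting. The weight forces four strands to leave $v$ and to pass from one current to the other at each of a sequence of scales. Each current then sees only well separated neutral groups of sources, and such groups can be decoupled. Insertion of sources at intermediate scales appears, for a different purpose, in the mixing theorem of \cite{ADC}. The main step is to bound the product of two such weights, whose marked points may be interlaced along the same strands. We reorient the strands so that deep interlacing becomes costly.

\subsection{Plan of the paper}

Section~\ref{sec:def} contains the definitions and the path representation. In Section~\ref{sec:ladders} we introduce the systems of sources, called ladders, and construct them from a central limit theorem. In Section~\ref{sec:cross} we show that a ladder makes the fourth cumulant large, which proves Theorem~\ref{thm:main}. Theorems~\ref{thm:gff} and \ref{thm:ir} are proved in Section~\ref{sec:3d}.

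\section{Definitions, notation, and some background}\label{sec:def}

\subsection{The model}\label{sec:model}

Let $J:\Z^d\to[0,\infty)$ be even and summable. In a finite set $\Lambda$, the spins have density
\[
Z_\Lambda^{-1}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J(x-y)\,\mathrm{Re}\,\sigma_x\bar\sigma_y\Big)
\]
with respect to the uniform law. The nearest neighbor model has $J(x)=\beta\mathbf 1_{|x|=1}$.

A \emph{charge} is a finitely supported $m:\Z^d\to\Z$. It is \emph{neutral} if $\sum_xm_x=0$. Write $\av m=\av{\prod_x\sigma_x^{m_x}}$, so that $\av m=\av{-m}\ge0$. By Ginibre's inequality \cite{Gi}, $\av m$ increases with $J$ and $\Lambda$. We use the limit $\Lambda\uparrow\Z^d$, which is translation invariant. If $G>0$ everywhere, then $\av m>0$ for every neutral $m$.

The unit charge at $x$ is $[x]$, and $[y]=\sum_i[y_i]$ for a tuple $y$. We regard a charge as a list of signed unit charges, whose positions may coincide. A \emph{pairing} matches the positive ones with the negative ones, and its pairs are called \emph{lines}. Let $G(P)$ be the product of $G(x-x')$ over the lines of $P$, and let $\per(m)=\sum_PG(P)$.

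For the nearest neighbor model we also use two classical facts. The first is the Messager--Miracle-Sol\'e inequality (see \cite{MM} and \cite[Appendix A]{EL}), in the form
\begin{equation}\label{eq:mms}
G(y)\le G(x)\qquad\text{if }|y|_\infty\ge|x|_1 .
\end{equation}
The second is the infrared bound \cite{FSS}: for $d=3$ and $\beta_c/2\le\beta<\beta_c$,
\begin{equation}\label{eq:ir}
\widehat G_\beta(k)\le C|k|^{-2},\qquad k\in[-\pi,\pi]^3 .
\end{equation}
It applies to our state because the periodic and free two-point functions agree for $\beta<\beta_c$. Indeed, the former decays exponentially \cite{Li,Ri}, and the Gaussian inequality below bounds the effect of removing the couplings across a distant boundary.

\subsection{Orientations and wirings}

The following representation is a form of the double currents of van Engelenburg and Lis \cite[Appendix A]{EL}. Let $M$ be a multigraph on $\Lambda$ with $M_e$ labeled copies of each pair $e$. Put $w(M)=Z_\Lambda^{-2}\prod_e(J_e/2)^{M_e}/M_e!$. Let $N_M(\alpha)$ count the orientations of $M$ in which outdegree minus indegree equals $\alpha$. Then, in $\Lambda$,
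\begin{equation}\label{eq:gram}
\av m\av{m'}=\sum_Mw(M)\,N_M(m+m')\,N_M(m-m').
\end{equation}
To see this, expand both expectations in directed edges, red for the first and blue for the second. A colored orientation of $M$ is the same thing as a pair of orientations: the given one, and the one with the blue edges reversed. Since $2NN'\le N^2+N'^2$, we recover Ginibre's inequality
\begin{equation}\label{eq:gin}
2\av m\av{m'}\le\av{m+m'}+\av{m-m'}.
\end{equation}
A similar positivity for Gaussian sums on lattices is used in \cite{RS}.

Given points $a_1,\dots,a_k$, attach a pendant edge at each of them, and call its free end a \emph{terminal}. Suppose every vertex $x$ now has even degree $2n_x$. A \emph{wiring} $\pi$ is a perfect matching of the half-edges at each vertex, and a matched pair is a \emph{passage}. A wiring decomposes the graph into $k/2$ arcs and some circles. Its weight is $\rho(\pi)=2^{\#\text{circles}}/\prod_xn_x!$. A balanced orientation is compatible with exactly $\prod_xn_x!$ wirings. Hence, for signs $t_i$,
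\begin{equation}\label{eq:wire}
N_M\Big(\sum_it_i[a_i]\Big)=\sum_\pi\rho(\pi)\,\mathbf 1\{\text{each arc joins terminals of opposite signs}\}.
\end{equation}

\begin{lemma}\label{l:split}
Let $\mathcal I$ be a family of neutral sublists of $m$. Suppose that for every pairing of $m$, some member of $\mathcal I$ is a union of its lines. Then $\av m\le\sum_{I\in\mathcal I}\av I\av{m-I}$.
\end{lemma}
\begin{proof}
By \eqref{eq:wire}, $N_M(m)\le\sum_IN_M(m-2I)$. Multiply by $w(M)N_M(m)$, sum over $M$, and use \eqref{eq:gram}.
\end{proof}

Write $m\setminus xx'$ for $m$ with two opposite unit charges deleted. For a fixed unit charge $x$ of $m$, and for neutral $m,m'$, the lemma gives
\begin{align}
\av m&\le\sum_{x'}G(x-x')\av{m\setminus xx'},\label{eq:one}\\
\av{m+m'}&\le\av m\av{m'}+\sum_{x\in m,\,x'\in m'}G(x-x')\av{(m+m')\setminus xx'}.\label{eq:two}
\end{align}
Iterating \eqref{eq:one} gives Bricmont's Gaussian inequality $\av m\le\per(m)$ \cite{Br}.

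\subsection{Marks}

Think of each passage as a unit interval inserted between its two edges. Let $\nu_x$ be $2/(n_x+1)$ times Lebesgue measure on the passages at $x$. Its mass is less than $2$. A \emph{mark} at $x$ is a point of one of these passages.

Cut the arcs and circles at marks $q_1,\dots,q_r$, obtaining \emph{pieces}. Signs $s_i$ for the marks and $t_i$ for the terminals are \emph{consistent} if the pieces can be oriented away from all positive marks and terminals and towards all negative ones. Let $\chi=2^{-\#\text{marked circles}}$ if the signs are consistent, and $\chi=0$ otherwise.

\begin{lemma}\label{l:marks}
For marks at $x_1,\dots,x_r$,
\[
\sum_\pi\rho(\pi)\int\chi\,\prod_id\nu_{x_i}(q_i)=N_M\Big(\sum_it_i[a_i]+2\sum_is_i[x_i]\Big)\prod_x\theta_x .
\]
Here $\theta_x=1$ if there is at most one mark at $x$, and $\theta_x\in[1,2]$ if there are exactly two, of equal sign. If there are at most $20$ marks at $x$, then $\theta_x\le C$.
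\end{lemma}
\begin{proof}
The number of admissible orientations of the pieces and unmarked circles is $2^{\#\text{circles}}\chi$. Fix the induced orientation of $M$ first. The remaining count factorizes over the vertices.

Write $n=n_x$. With one mark, there are $(n+1)!/2$ choices of the matching and of the marked passage, so $\theta_x=1$. With two marks of equal sign there are $(n+2)!/4$, so $\theta_x=(n+2)/(n+1)$. In general, call a passage unbalanced if its edges both enter or both leave $x$. At most $Cn!(n+1)^u$ matchings have $u\le20$ unbalanced passages. Each such passage must carry a mark, and this restricts the marks to a set of measure at most $C(n+1)^{-u}$.
\end{proof}

\subsection{Further notation}

In Sections~\ref{sec:ladders} and \ref{sec:cross} we assume that $G\asymp g$ as in Theorem~\ref{thm:main}. We may take $g$ continuous and strictly decreasing. By the theorems of Karamata and Potter \cite{BGT}, and since $2p<d$, there is $\gamma\in(0,1)$ such that for $1\le r\le R$,
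\begin{equation}\label{eq:rv}
g(10r)\ge cg(r),\qquad\sum_{|x|\le r}G(x)^2\le Cr^dg(r)^2,\qquad\Big(\frac rR\Big)^d\le C\Big(\frac{g(R)}{g(r)}\Big)^{2+\gamma/2}.
\end{equation}
Given a small $\kappa>0$ and $r_1\ge10$, set
\[
g_j=\kappa^{2(j-1)}g(r_1)\quad(j\ge0),\qquad g(r_j)=g_j,\quad A_j=\{x\in\Z^d:r_j\le|x|<2r_j\}\quad(j\ge1).
\]
We take $\kappa$ so small that $r_{j+1}\ge10r_j$. The set $A_0$ is a subset of $\{|x|\le r_1/5\}$, to be specified.

The constants $c,C$ depend only on $d$, $J$ and $g$, and never on $\kappa$ or $r_1$. Those written $c_\kappa,C_\kappa$ may also depend on $\kappa$.

\section{Ladders}\label{sec:ladders}

\subsection{Preliminaries}

We place points in the \emph{cells} of a tree. With one center $v$, the cells are the levels $0,\dots,n$, and they form a path, the \emph{trunk}. In this case we put $h=0$ and $v'=v$. With two centers $v,v'$ satisfying $|v-v'|\ge2r_h$, where $1\le h\le n$ and $A_0=\{0\}$, the trunk has levels $h,\dots,n$. Two \emph{branches} with levels $0,\dots,h-1$, one for each center, are attached at level $h$.

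A point in a branch cell of level $j$ lies in the translate of $A_j$ by the center of that branch. A point in a trunk cell lies in $v+A_j$ or $v'+A_j$. At level $n$ it may instead lie in $\mathbb B_n=\{|x|\le3r_n\}$. Each point is either \emph{fixed}, or \emph{averaged} uniformly and independently over its range. Fixed trunk points occur only with one center, and lie in $v+A_j$. Averaged points of level $0$ occur only if $g_0\ge1$.

The \emph{length} of a line is the tree distance between its cells, and $|P|$ is the total length of a pairing $P$. The \emph{flux} of a neutral charge across a tree edge is the total charge below that edge. The number of lines crossing an edge is at least the absolute value of the flux.

\begin{lemma}\label{l:diagram}
Consider one or two neutral lists with $k$ unit charges in total. Suppose that each point is used at most once in each list, and each cell has at most $20$ points. Suppose also that fixed points of the same cell have the same sign within each list. Then
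\[
\sum_{|P_1|+|P_2|\ge T}\E\big[G(P_1)G(P_2)\big]\le C^k(2\kappa)^T\prod_{\text{\rm unit charges}}g_{\text{\rm level}}^{1/2},
\]
where $P_1,P_2$ range over pairings of the two lists.
\end{lemma}
\begin{proof}
Consider a line between cells of levels $j,j'$, and let $i$ be the highest level on the tree path between them. Then $g_i=(g_jg_{j'})^{1/2}\kappa^{\text{length}}$. If one end is averaged and has level $i$, the factor $G$ of this line has $L^2$ norm at most $Cg_i$, by \eqref{eq:rv}. In all other cases the ends are at distance at least $r_i/2$, so $G\le Cg_i$.

Each averaged point lies on at most two lines. By the generalized H\"older inequality \cite{Fi}, the expectation is at most the product of these norms. Finally, $\sum_P2^{-|P|}\le C^k$, because there are boundedly many points at each tree distance from a given one.
\end{proof}

The Gaussian inequality loses a factor at every scale. The next lemma applies it only to the upper part of a configuration. A \emph{stack} is a list of neutral blocks, ordered from bottom to top.

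\begin{lemma}\label{l:peel}
Let a neutral charge $m$ consist of two stacks and some loose unit charges. Then
\[
\av m\le\sum\av{\text{\rm remainder of the first stack}}\av{\text{\rm remainder of the second}}\sum_P2^{\#\text{\rm lines}}G(P).
\]
The first sum is over the numbers of blocks removed from the tops of the stacks. The second is over pairings of the loose charges and the removed blocks with the following property.
\begin{itemize}
\item[$(*)$] For each removed block, some line has exactly one end in the union of this block and the blocks below it in its stack.
\end{itemize}
\end{lemma}
\begin{proof}
If there is a loose charge, apply \eqref{eq:one} to the first one. Otherwise apply \eqref{eq:two} to the two remaining stacks, and stop in the product term. Whenever a new line touches a block, make the unpaired charges of this block and of all blocks above it loose. This line verifies $(*)$ for those blocks.

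The lines created by \eqref{eq:two} appear from top to bottom. So a run of the procedure is determined by $P$ and the set of these lines.
\end{proof}

\subsection{Definition and decoupling}

For quadruples $y^j\in A_j^4$, put
\[
m_j=[y^{j+1}]-[y^j],\qquad B_0=B_1=0,\qquad B_{j+2}=B_j+m_j .
\]
Thus $B_j$ is a stack with blocks $\dots,m_{j-4},m_{j-2}$.

A \emph{$(\kappa,\lambda)$-ladder} is a choice of $r_1$, $A_0$ and $y^0$, together with a family of \emph{admissible} sequences $(y^0,\dots,y^j)$. The family contains $(y^0)$, is closed under truncation, and satisfies the following conditions.
\begin{itemize}\itemsep0pt
\item Each admissible sequence ending at level $j$ has at least $\lambda|A_{j+1}|^4$ admissible extensions to level $j+1$.
\item Along an admissible sequence, $\av{m_j}\ge\lambda g_{j+1}^4$, and each $y^j$ with $j\ge1$ has distinct entries.
\end{itemize}
The ladder is \emph{rooted} if $A_0=\{0\}$ and $g_0\ge1$. Define
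\[
W_l=\sum_{(y^0,\dots,y^l)\text{ admissible}}\ \av{B_l}\av{B_{l+1}}\prod_{j=1}^l|A_j|^{-4},\qquad\text{so that }W_0=1.
\]

\begin{lemma}\label{l:dec}
If $\kappa\le c\lambda^2$, then along admissible sequences
\begin{equation}\label{eq:dec}
\av{B_{j+2}}\ge\tfrac12\lambda g_{j+1}^4\av{B_j},\qquad\text{and consequently}\qquad W_{j+1}\ge\tfrac12\lambda^2g_{j+1}^4W_j .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $j$. Apply Lemma~\ref{l:peel} to the stack $B_j$ and the one-block stack $-m_j$. Apart from $\av{B_j}\av{m_j}$, every term removes $m_j$ and $s\ge1$ blocks of $B_j$.

In such a term, four lines cross the edge between levels $i$ and $i+1$ for each removed $m_i$. By $(*)$, a line also crosses each of the $s$ gaps between the removed blocks. Note that $(g_ig_{i+1})^2\kappa^4=g_{i+1}^4$. By Lemma~\ref{l:diagram} and the induction hypothesis,
\[
\av{B_j-m_j}\le\av{B_j}\av{m_j}+\sum_{s\ge1}(C\kappa/\lambda)^sg_{j+1}^4\av{B_j}\le\av{B_j}\big(\av{m_j}+\tfrac12\lambda g_{j+1}^4\big).
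\]
Now \eqref{eq:gin} gives $\av{B_j+m_j}\ge\av{B_j}(\av{m_j}-\frac12\lambda g_{j+1}^4)$, as required.
\end{proof}

For later use, note that \eqref{eq:gram} gives
\begin{equation}\label{eq:alt}
\av{B_n}\av{B_{n+1}}=\sum_Mw(M)\,N_M([y^n]-[y^0])\,N_M(\zeta),
\end{equation}
where
\[
\zeta=\sum_{j<n}(-1)^jm_j=-[y^0]+2\sum_{0<j<n}(-1)^{j-1}[y^j]+(-1)^{n-1}[y^n].
\]
The flux of $\zeta$ across successive edges is $-4,4,-4,\dots$

\subsection{A central limit theorem produces a rooted ladder}

Suppose that the conclusion of Theorem~\ref{thm:main} fails, and let $V=\av{|\Phi_L(f)|^2}$. Then $V\le C_fL^{2d}g(L)$. The Gaussian inequality gives $\av{|\Phi_L(f)|^{2k}}\le k!V^k$, so all moments converge. By rotation invariance, $\av{|\Phi_L(f)|^{2k}}/V^k\to k!$.

The difference $k!V^k-\av{|\Phi_L(f)|^{2k}}$ is a weighted sum of the nonnegative numbers $\per(m)-\av m$, and $f$ is bounded below on some ball. By translation invariance, for each $k$,
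\begin{equation}\label{eq:clt}
R^{-2kd}\sum_{|x_i|,|y_i|\le R}\big(\per([x]-[y])-\av{[x]-[y]}\big)=o\big(g(R)^k\big),
\end{equation}
where $x$ and $y$ are $k$-tuples.

\begin{proposition}\label{p:ladder}
If \eqref{eq:clt} holds for $k=4$, then for every $\delta>0$ there are rooted $(\kappa,\kappa^\delta)$-ladders with arbitrarily small $\kappa$.
\end{proposition}
\begin{proof}
\emph{Short steps.} Fix a small $\kappa_1$. Take radii $\hat r_0<\hat r_1<\cdots$ with $\hat g_j=g(\hat r_j)=\kappa_1^{2j}\hat g_0$, and let $\hat A_j$ be the corresponding annuli. There is $\lambda_0\le\frac12$, independent of $\kappa_1$, such that $\per([z]-[y])\ge2\lambda_0\hat g_{j+1}^4$ for $(y,z)\in\hat A_j^4\times\hat A_{j+1}^4$.

Call such a pair bad if two of its points coincide or if $\av{[z]-[y]}<\lambda_0\hat g_{j+1}^4$. The ratios $\hat r_{j+1}/\hat r_j$ are bounded. So by \eqref{eq:clt}, if $\hat r_0$ is large, the proportion of bad pairs is at most $\frac1{16}$ for every $j$.

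Let $\mathcal G_j$ be the set of $y$ for which at most a quarter of the $z$ are bad. It contains at least three quarters of $\hat A_j^4$. For $y\in\mathcal G_j$, at least half of all $z$ are not bad and lie in $\mathcal G_{j+1}$. Hence every $y\in\mathcal G_j$ starts a $(\kappa_1,\lambda_0)$-ladder with $A_i=\hat A_{j+i}$ and $y^i\in\mathcal G_{j+i}$.

\emph{Long steps.} Take this ladder, fix $n\ge1$, and write $z=y^n$. Let $V_z(M)$ be the average of $\mathbf 1_{\text{admissible}}N_M(\zeta)$ over $y^1,\dots,y^{n-1}$. By \eqref{eq:alt} and the Cauchy--Schwarz inequality,
\[
W_n^2\le\E_z\big[\mathbf 1_{z\in\mathcal G_{j+n}}\av{[z]-[y]}\big]\cdot\limsup_{\Lambda\uparrow\Z^d}\E_z\sum_Mw(M)V_z(M)^2 .
\]
The last factor is at most the average of $\av{\frac12(\zeta+\zeta')}\av{\frac12(\zeta-\zeta')}$, where $\zeta'$ has the same ends as $\zeta$ and independent intermediate points. The charge $\frac12(\zeta+\zeta')$ has flux $\pm4$ across every edge. By the Gaussian inequality and Lemma~\ref{l:diagram}, the factor is at most
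\[
C^n\kappa_1^{4n}g_0^2g_n^2\prod_{0<i<n}g_i^8=C^ng_n^4\prod_{0<i<n}g_i^8 .
\]
By \eqref{eq:dec}, $W_n\ge(\lambda_0^2/2)^n\prod_{i=1}^ng_i^4$. So the first factor is at least $c^ng_n^4$.

Also $\av{[z]-[y]}\le Cg_n^4$ for all $z$. We conclude that there is $c_1\in(0,\frac12)$, independent of $\kappa_1$, with the following property. For all $j\ge0$, $n\ge1$ and $y\in\mathcal G_j$, a proportion at least $c_1^n$ of all $z\in\hat A_{j+n}^4$ satisfy
\begin{equation}\label{eq:long}
z\in\mathcal G_{j+n}\qquad\text{and}\qquad\av{[z]-[y]}\ge c_1^n\hat g_{j+n}^4 .
\end{equation}

\emph{The root.} Choose $\kappa_1$ with $\kappa_1^\delta\le c_1$, and then fix $\hat r_0$. Put $\kappa=\kappa_1^n$ and $r_1=\hat r_0$, so that $A_i=\hat A_{(i-1)n}$ for $i\ge1$. Let $A_0=\{0\}$. Admit every $y^1\in\mathcal G_0$, and extend sequences using \eqref{eq:long}.

The finitely many numbers $\av{[y^1]-4[0]}$ are positive and do not depend on $n$. For large $n$ they exceed $\kappa^\delta g_1^4$, and $g_0\ge1$. This is the required ladder.
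\end{proof}

\section{Two paths meet}\label{sec:cross}

For a quadruple $a$, let $U(a)$ be the sum of $\per(m)-\av m$ over the three charges $m=[a_1]+[a_i]-[a_j]-[a_k]$ with $\{i,j,k\}=\{2,3,4\}$. Put $\varepsilon=\gamma/16$ and $\delta=\varepsilon/8$.

\begin{proposition}\label{p:cross}
If $\kappa$ is small enough and a rooted $(\kappa,\kappa^\delta)$-ladder exists, then for all $n\ge2$,
\[
|A_n|^{-4}\sum_{a\in\mathbb B_n^4}U(a)\ge c_\kappa g_n^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, then \eqref{eq:clt} holds, and Proposition~\ref{p:ladder} supplies the ladder. The conclusion of Proposition~\ref{p:cross} contradicts \eqref{eq:clt} for $k=2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:cross}}

Write $\lambda=\kappa^\delta$, and note that Lemma~\ref{l:dec} applies. We work in a finite $\Lambda$ and let $\Lambda\uparrow\Z^d$ with $n$ fixed. The moment bounds below are reduced to finite sums of correlation functions before the ladder is used, so we suppress this limit.

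Let $\mu$ give weight $|A_n|^{-4}w(M)\rho(\pi)\rho(\pi')$ to $(a,M,\pi,\pi')$. Here $a\in\mathbb B_n^4$, and $\pi,\pi'$ are wirings of $M$ with terminals at $a$. Let $\mathcal D$ be the event that $\pi$ and $\pi'$ pair the terminals differently.

Let $Z_1,Z_2,Z_3$ be the $\rho$-weights of the three ways to pair the terminals. By \eqref{eq:wire}, the three neutral choices of signs have orientation counts $N_i=Z_1+Z_2+Z_3-Z_i$. By \eqref{eq:gram},
\[
U(a)=\sum_Mw(M)\Big(2\sum_{i<j}N_iN_j-\sum_iN_i^2\Big)=4\sum_Mw(M)\sum_{i<j}Z_iZ_j .
\]
So it suffices to show that $\mu(\mathcal D)\ge c_\kappa g_n^2$.

Let $\mathcal V=\{v\in\lceil2r_1\rceil\Z^d:|v|\le r_n\}$. For $v\in\mathcal V$, let $H_v(\pi)\le4$ be the $\nu_v\otimes\nu_v$-measure of the pairs of marks lying on different arcs. This is $\int\chi$ for two negative marks at $v$ and four positive terminals.

Next, consider $y^1,\dots,y^{n-1}$ for which $(y^0,\dots,y^{n-1},a-v)$ is admissible, where $a-v$ is the translated quadruple. Place two negative marks at $v$, and a mark of sign $(-1)^{j-1}$ at each point $v+y^j_i$, $0<j<n$. Give the terminals the sign $(-1)^{n-1}$. Let $F_v(\pi')$ be $\int\chi$ for these marks on $\pi'$, summed over the $y^j$ with weight $\prod_{0<j<n}|A_j|^{-4}$. Define
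\[
X_v=H_v(\pi)F_v(\pi'),\qquad X=\sum_{v\in\mathcal V}X_v .
\]
By Lemma~\ref{l:marks} and \eqref{eq:alt}, $\int X_v\,d\mu\ge W_n$.

Suppose two passages at $v$ lie on different arcs of $\pi$. Their four half-edges can be matched in three ways. These give the three pairings of the terminals, leave the circles unchanged, and keep the two passages on different arcs. (Compare the exchange argument of \cite{LPS}.) As $F_v$ does not depend on $\pi$,
\begin{equation}\label{eq:first}
\int_{\mathcal D}X\,d\mu=\tfrac23\int X\,d\mu\ge\tfrac23|\mathcal V|W_n .
\end{equation}

For $v\ne v'$, let $h\in[1,n]$ be the largest level with $|v-v'|\ge2r_h$. For $v=v'$, let $h=0$.

\begin{claim}\label{c:second}
$\displaystyle\int X_vX_{v'}\,d\mu\le C_\kappa W_n^2\,g_n^{-2}\,\kappa^{-(4+\gamma/2)(n-h)}$.
\end{claim}

By \eqref{eq:rv}, the proportion of pairs with a given $h$ is at most $C_\kappa\kappa^{(4+\gamma)(n-h)}$. So the claim gives $\int X^2d\mu\le C_\kappa|\mathcal V|^2W_n^2g_n^{-2}$. Together with \eqref{eq:first} and the Cauchy--Schwarz inequality, this yields $\mu(\mathcal D)\ge c_\kappa g_n^2$.\qed

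\subsection{Proof of Claim~\ref{c:second}}

We use the tree associated with $v,v'$ and $h$. Each mark is put in the cell of its level, on the branch of its own center if that level is below $h$. The terminals are put in cell $n$.

\medskip\noindent\emph{Step 1: the first wiring.}
Let $v\ne v'$. In $H_vH_{v'}$ each arc carries one mark at $v$ and one at $v'$. Make the former negative and the latter positive, and choose the signs of the terminals consistently. By Lemma~\ref{l:marks},
\[
\sum_\pi\rho(\pi)H_vH_{v'}\le C\sum_\alpha N_M(\alpha),\qquad\alpha=\sum_it_i[a_i]-4[v]+4[v'],
\]
where the sum is over neutral choices of $t$. For $v=v'$, use $H_v\le4$ to get the same bound with $\alpha=[a]-4[v]$. The flux of $\alpha$ is $\pm4$ across every branch edge in the first case, and across every trunk edge in the second. We now fix $\alpha$.

\medskip\noindent\emph{Step 2: the diagram of the second wiring.}
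The product $F_vF_{v'}$ is an integral over two families of marks, each consistent on its own. Let $O$ and $O'$ be orientations that witness this. The integrand is at most $2^{-\#\text{circles marked by either family}}$. Cut $\pi'$ at the marks of both families.

Suppose $v\ne v'$. For $j<h$, the marks of $v$ with level at most $j$ have total $O$-charge $\pm4$. So the number of pieces leaving this set of marks is even and at least four. For $j=0$ it is exactly four.

Let $l<h$ be the largest level at which this number is four, and let $S$ be the set of marks of $v$ with level at most $l$. The four pieces leaving $S$ all point the same way under $O$. Define $l'$ and $S'$ likewise. Call the marks of $S\cup S'$ \emph{deep}, and the others \emph{upper}. If $v=v'$, all marks are upper, and we put $l=l'=0$.

Contract $S$ and $S'$ to single nodes in cells $l$ and $l'$, and discard their internal pieces. The remaining pieces are the lines of a graph $\Gamma$ on $S$, $S'$, the upper marks and the terminals. It has no self-loops, since a circle carries an even number of marks from each family.

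There are $b=(h-l)+(h-l')$ branch edges above the deep cells, and $D=n-h$ trunk edges. Let $\ell_b$ and $\ell_t$ be the numbers of crossings of these edges by lines of $\Gamma$, and let $|\Gamma|=\ell_b+\ell_t$. The fluxes of $O$ and $O'$ and the maximality of $l,l'$ give
\begin{equation}\label{eq:len}
|\Gamma|\ge4(b+D),\qquad\ell_b\ge6b-4 .
\end{equation}

We estimate the contribution of each $(l,l',\Gamma)$ separately. We keep the admissibility of the two deep sequences, and drop all other admissibility constraints. The positions of the upper marks and of the terminals are then averaged.

\medskip\noindent\emph{Step 3: a new orientation.}
Consider acyclic orientations of $\Gamma$ in which all lines at $S$ point outwards and all lines at $S'$ point inwards. Such an orientation extends to the internal pieces of $S$ and $S'$, using $O$ and $O'$ or their reversals. The deep marks of each family thus keep their signs, up to a common sign. Each upper mark becomes positive, negative, or \emph{neutral} (one line in, one out).

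For each of the $b+D$ edges $e$, let $\phi_e$ be the resulting flux and $\alpha_e$ the flux of $\alpha$. Define $\cost=\sum_e\max(|\phi_e|,|\alpha_e|)$. We show that some such orientation has
\begin{equation}\label{eq:cost}
\cost\ge4b+(4-8\varepsilon)D+\tfrac\varepsilon3|\Gamma|-C .
\end{equation}

If $v=v'$, orient the lines along a total order of the nodes that is increasing in level. Then $\cost\ge\max(4D,|\Gamma|)$, which suffices. For $v\ne v'$ we compare two choices.

For the first, order the nodes as follows: $S$, the rest of its branch by increasing level, the trunk, the other branch by decreasing level, and $S'$. Orient all lines along this order. All lines crossing a given branch edge point the same way, so $\cost\ge\ell_b$.

For the second, call a line \emph{free} if it does not touch $S$ or $S'$. At most eight lines are not free. Let $T$ be the number of crossings of trunk edges by free lines, so that $T\ge\ell_t-8D$.

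Under $O$, the flux across successive trunk edges alternates between $4$ and $-4$. The part $u$ of it carried by non-free lines changes at most eight times along the trunk. On two consecutive edges with the same $u$, the free lines make at least $|4-u|+|-4-u|\ge8$ crossings. Therefore
\[
T\ge4D-68,\qquad\text{and hence}\qquad3T\ge\ell_t-136 .
\]
Orient the free lines along a total order that is increasing in level, or all against it. If $T_e$ free lines cross a trunk edge $e$, the two fluxes have the form $u_e\pm T_e$, and $|u_e+T_e|+|u_e-T_e|\ge2T_e$. So one of the two orientations has $\cost\ge4b+T$.

The better of our two choices has
\[
\cost\ge(1-\varepsilon)(4b+T)+\varepsilon\ell_b=4b+(1-2\varepsilon)T+\varepsilon T+\varepsilon(\ell_b-4b).
\]
By \eqref{eq:len}, $3(\ell_b-4b)\ge\ell_b-8$. This proves \eqref{eq:cost}. Fix such an orientation of $\Gamma$.

\medskip\noindent\emph{Step 4: removing the neutral marks.}
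Lemma~\ref{l:marks} does not allow neutral marks, so we eliminate them one at a time. Let $q$ be a neutral mark of level $j$, and fix all other marks. For the oriented diagram to be realized, $q$ must lie on a piece, of the configuration without $q$, that joins the two neighbors of $q$ in the diagram. By acyclicity these neighbors are distinct nodes, so there are at most four such pieces.

Let $x$ be the mass of one of them, for the measure that integrates $q$. We use
\[
x\le g_j+x^2/g_j .
\]
The first term corresponds to deleting $q$. The second corresponds to replacing $q$ by two marks of the same level on that piece. Make the first of them negative and the second positive, and reverse the part between them.

In both cases the oriented diagram stays acyclic, and the total charge of each cell is unchanged. The set of marked circles is also unchanged, because by acyclicity each of them carries a mark that is not neutral.

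We arrive at $C^{b+D+1}$ terms at most, each an integral of $\chi$ for a family of signed marks. Each term carries a factor $g_j$ for every deleted mark and $g_j^{-1}$ for every doubled mark. Only $v$, $v'$ and the vertices of upper marks can carry several marks. So Lemma~\ref{l:marks} bounds the sum over $\pi'$ by $C^{b+D+1}N_M(\alpha')$, where $\alpha'$ is the charge of the marks and terminals. Its fluxes are the $\phi_e$.

\medskip\noindent\emph{Step 5: summation.}
By \eqref{eq:gram}, summing over $M$ gives
\[
\av{\tfrac12(\alpha+\alpha')}\av{\tfrac12(\alpha-\alpha')}.
\]
Each upper mark contributes one unit charge to each factor, and each terminal contributes to exactly one factor. The deep marks of $v$ contribute $\pm B_{l+1}$ to one factor and $\pm(B_l-[y^l])$ to the other, translated by $v$. The same holds for $v'$.

Apply Lemma~\ref{l:peel} to each factor. The stacks are the $B$'s, and everything else is loose, including $[y^l]$ and its analogue for $v'$. The two pairings together cross each of the $b+D$ edges at least
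\[
\tfrac12|\alpha_e+\phi_e|+\tfrac12|\alpha_e-\phi_e|=\max(|\alpha_e|,|\phi_e|)
\]
times. A removed block $m_i$ forces four more crossings of its own edge. By $(*)$, it also forces a crossing of the next edge, across which its factor has zero flux. So if $s$ blocks are removed in all, the total length is at least $\cost+5s$.

Apply Lemma~\ref{l:diagram} with the deep points fixed, and use \eqref{eq:dec} to restore the removed blocks to their stacks. Each removed block then contributes a factor $C\kappa/\lambda\le\frac12$, so the sums over the removed blocks converge. Each original upper mark of level $j$ contributes $g_j$, whether it was kept, deleted or doubled. Summing over the two deep sequences, we bound the contribution of $(l,l',\Gamma)$ by
\[
C^{b+D+1}(2\kappa)^{\cost}\;W_lW_{l'}\;g_l^2g_{l'}^2g_n^2\prod_{l<j<n}g_j^4\prod_{l'<j<n}g_j^4 .
\]
For $v=v'$, the factor $g_0^4$ comes from the four marks of level $0$.

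By \eqref{eq:dec},
\[
W_n\ge(\lambda^2/2)^{n-l}\,\kappa^{4(n-l)}\,W_l\,g_l^2g_n^2\prod_{l<j<n}g_j^4,
\]
and likewise for $l'$. Since $(n-l)+(n-l')=b+2D$, the contribution is at most
\[
C(C\lambda^{-4})^{b+D}(2\kappa)^{\cost}\,\kappa^{-4b-8D}\,W_n^2g_n^{-2}.
\]
By \eqref{eq:len}, $\frac\varepsilon3|\Gamma|\ge\varepsilon(b+D)+\frac\varepsilon{12}|\Gamma|$. For small $\kappa$ we have $(2\kappa)^{\varepsilon/12}\le\frac12$. As in Lemma~\ref{l:diagram}, $\sum_\Gamma2^{-|\Gamma|}\le C^{b+D+1}$. Using \eqref{eq:cost} and $\lambda^{-4}=\kappa^{-\varepsilon/2}$, we obtain
\[
\int X_vX_{v'}\,d\mu\le C_\kappa W_n^2g_n^{-2}\,\kappa^{-(4+8\varepsilon)D}\sum_{l,l'}(C\kappa^{\varepsilon/2})^{b+D}.
\]
The last sum is bounded for small $\kappa$, and $8\varepsilon=\gamma/2$. This proves the claim.\qed

\section{The nearest neighbor model in three dimensions}\label{sec:3d}

\subsection{Proof of Theorem~\ref{thm:gff}}

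Suppose that $g$ is regularly varying and that, for all nonnegative $f,f'\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:cov}
\frac{\av{\Phi_L(f)\overline{\Phi_L(f')}}}{L^6g(L)}\longrightarrow\iint\frac{f(x)f'(y)}{|x-y|^p}\,dx\,dy .
\end{equation}
Then $G(x)\asymp g(|x|)$. To see this, take $L=|x|$ and use \eqref{eq:mms}. For the upper bound, let $f,f'$ be supported within distance $\frac1{10}$ of $0$. For the lower bound, translate $f'$ by $3e_1$.

Now assume the convergence in Theorem~\ref{thm:gff}, and let $V_f(L)=\av{|\Phi_L(f)|^2}$ for $f\ge0$. The Gaussian inequality bounds the fourth moment by $2V_f^2$. By tightness and the Paley--Zygmund inequality, $V_f(L)/a_L^2$ is bounded. By uniform integrability it converges to the limiting variance.

Since $V_f(sL)=V_{f(\cdot/s)}(L)$, we get $V_f(sL)/V_f(L)\to s^{6-p}$ for $f\not\equiv0$. So $a_L^2\sim L^6g(L)$ with $g$ regularly varying of index $-p$. Polarization gives \eqref{eq:cov}, and hence $G\asymp g$. This contradicts Theorem~\ref{thm:main}.\qed

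\subsection{The free covariance forces a Gaussian limit}

The next proposition rests on a Euclidean version of the Jost--Schroer--Pohlmeyer theorem \cite{P}. We give a proof that does not assume rotation invariance.

Let $\mathcal N$ be the set of vectors $\pm e_i$ and $\pm e_i\pm e_j$, $i\ne j$. For $\xi\in\mathcal N$, the plane $x\cdot\xi=0$ separates the lattice, and the reflection in it is a symmetry. By the Markov property, our state is reflection positive with respect to this plane.

\begin{proposition}\label{p:free}
The convergence \eqref{eq:cov} cannot hold with $p=1$ and $g$ regularly varying of index $-1$.
\end{proposition}
\begin{proof}
Assume that it holds. We show that all moments have Gaussian limits, which contradicts Theorem~\ref{thm:main}.

By the Gaussian inequality we can pass to a subsequence along which all moments of the fields $\Phi_L/(L^3g(L)^{1/2})$ converge. The limits have densities $S_k(x;y)$, with $k$ positive and $k$ negative charges, and
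\[
0\le S_k(x;y)\le\Pi_k(x;y):=\per\big(|x_i-y_j|^{-1}\big)_{i,j\le k}.
\]
They define a translation invariant functional $\av\cdot$ on polynomials in symbols $\varphi(f),\bar\varphi(f)$. It is reflection positive for every plane orthogonal to some $\xi\in\mathcal N$.

Let $P,Q$ be polynomials whose supports are strictly separated by such a plane, with $\xi$ pointing towards $P$. Write $\tau$ for translations. We use two facts.
\begin{itemize}\itemsep0pt
\item[(i)] The function $t\mapsto\av{(\tau_{t\xi}P)Q}$ is analytic on $[0,\infty)$. Indeed, these translations form a self-adjoint contraction semigroup on the Osterwalder--Schrader space \cite[Chapter 6]{GJ}.
\item[(ii)] If $P=\varphi(\Delta f)$, with $f$ supported on the side of $P$, then $\av{PQ}=0$. Indeed, the reflection norm of $P$ vanishes, since $1/|x|$ is harmonic away from $0$.
\end{itemize}

Consider a configuration in which the first coordinate of $x_1$ differs from those of all other points. Take test functions supported near these points, with $f$ near $x_1$. Let $P$ be the product of the fields with larger first coordinate, and $Q$ the product of those with smaller first coordinate.

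Translate $P$ successively in the directions $e_1$, $e_1+e_2$, $e_2$ and $e_2-e_1$. If each move is long enough, (i) applies to the next one. After the last move, a plane orthogonal to $e_1$ separates $f$ from all other fields, so the expectation with $\varphi(\Delta f)$ vanishes by (ii). Applying (i) backwards four times gives $\av{P\varphi(\Delta f)Q}=0$.

The same argument applies to each coordinate. So, for almost all positions of the other points, $S_k$ is harmonic in $x_1$ outside a finite set. Since $0\le S_k\le\Pi_k$, the theorems of B\^ocher and Liouville show that it is a linear combination of the functions $|x_1-y_j|^{-1}$. This holds for every $x_i$, and so
\[
S_k(x;y)=\sum_{u:\{1,\dots,k\}\to\{1,\dots,k\}}c_u(y)\prod_i|x_i-y_{u(i)}|^{-1}.
\]
Let all $x_i\to y_{u(i)}$ at the same rate. The bound by $\Pi_k$ forces $c_u=0$ unless $u$ is a permutation. By symmetry in the $x_i$, $S_k=c(y)\Pi_k$. Exchanging $x$ and $y$ shows that $c$ is a constant, and $c\le1$.

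Finally, iterating \eqref{eq:gin} bounds $\prod_i|x_i-y_i|^{-1}$ by the average of $S_k$ over the $2^k$ ways to exchange $x_i$ with $y_i$. Letting $y_i\to x_i$ gives $c\ge1$. Thus $S_k=\Pi_k$ along every subsequence, as claimed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ir}}

If $G(x)\sim\ell(|x|)/|x|$, then \eqref{eq:cov} holds with $p=1$. So the second assertion follows from Proposition~\ref{p:free}.

For the first we use the spectral representation, as in \cite[Section 5]{ADC}, to show that a sharp infrared bound would give an isotropic limit. Rotational invariance of two-point functions is studied in \cite{Q}.

Let $\beta<\beta_c$, $\xi\in\mathcal N$ and $k\perp\xi$, and put $c_t=\sum_{x\cdot\xi=t}G_\beta(x)e^{ik\cdot x}$. This sequence is real, even and summable. By reflection positivity, the matrix $(c_{t+t'})_{t,t'\ge0}$ is positive semidefinite. So $c_t=\int z^{|t|}\omega(dz)$ for a positive measure $\omega$ on $(-1,1)$, and
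\begin{equation}\label{eq:spec}
\widehat G_\beta(k+s\xi)=\int\frac{1-z^2}{(1-z)^2+zu}\,\omega(dz),\qquad u=2-2\cos s .
\end{equation}
Let $K(u)$ be the contribution of $z\ge0$. If $|k+s\xi|\le1$, the contribution of $z<0$ is at most $\widehat G_\beta(k+(s+\pi)\xi)$, which is bounded by \eqref{eq:ir}. In this range, therefore,
\begin{equation}\label{eq:K}
0\le\widehat G_\beta(k+s\xi)-K(u)\le C,\qquad K\text{ is nonincreasing},\qquad uK(u)\text{ is nondecreasing}.
\end{equation}
Also $1/K$ is concave unless $K\equiv0$, being a parallel sum of nonnegative affine functions.

As $\beta\uparrow\beta_c$, $G_\beta$ increases to $G$. By \eqref{eq:ir} and \eqref{eq:spec}, the functions $\widehat G_\beta$ are locally equicontinuous where no $\sin k_i$ vanishes, so a subsequence converges almost everywhere. Take pointwise limits along a free ultrafilter on this subsequence. We obtain a version $\widehat G$ of the Fourier transform of $G$, defined for all $k\ne0$. It satisfies \eqref{eq:ir}, \eqref{eq:K} and the concavity property.

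By \eqref{eq:K}, the limit $A=\lim_{s\to0}s^2\widehat G(se_1)$ exists. Up to lattice symmetries, any $k$ is reached from $|k|_\infty e_1$ by two moves that increase $|s|$ in coordinate directions. Likewise, $|k|_1e_1$ is reached from $k$ by two such moves in diagonal directions. Hence, for small $k$,
\begin{equation}\label{eq:sandwich}
\widehat G(|k|_1e_1)-C\le\widehat G(k)\le\widehat G(|k|_\infty e_1)+C .
\end{equation}

Suppose $A>0$. Then $\widehat G(k)\asymp|k|^{-2}$ near $0$, and so $1/\widehat G=1/K+O(|k|^4)$. Put $E(k)=1/\widehat G(k)-|k|^2/A$. Assume that, for a given $\xi\in\mathcal N$,
\begin{equation}\label{eq:dir}
\limsup|k|^2\widehat G(k)\le A\qquad\text{as }k\to0\text{ and }k/|k|\to\xi/|\xi| .
\end{equation}
We claim that, for $k\perp\xi$, $0\le s\le s'$, $k+s\xi\ne0$ and $q=|k+s'\xi|\to0$,
\begin{equation}\label{eq:mono}
E(k+s'\xi)\ge E(k+s\xi)-o(q^2).
\end{equation}
Indeed, let $s''=Tq$ with $T$ large. By concavity, the slope of $1/K$ between the values of $u$ at $s$ and $s'$ is at least its slope between those at $s'$ and $s''$. By \eqref{eq:dir}, the latter is at least $|\xi|^2/A-o(1)$ as $q\to0$ and then $T\to\infty$. This gives \eqref{eq:mono}.

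By \eqref{eq:sandwich}, condition \eqref{eq:dir} holds for the coordinate directions. The coordinate moves then give $E(k)\ge E(|k|_\infty e_1)-o(|k|^2)=-o(|k|^2)$. So \eqref{eq:dir} holds for every $\xi$, and the diagonal moves give $E(k)\le E(|k|_1e_1)+o(|k|^2)=o(|k|^2)$.

Thus $\widehat G(k)\sim A/|k|^2$. By dominated convergence, \eqref{eq:cov} holds with $p=1$ and $g(L)=A/(4\pi L)$. This contradicts Proposition~\ref{p:free}.

Therefore $A=0$, and $\widehat G(k)=o(|k|^{-2})$ by \eqref{eq:sandwich}. Dominated convergence now gives $\av{|\Phi_L(f)|^2}=o(L^5)$ for $f\in C_c^\infty(\R^3)$. Take $f\ge0$ supported within distance $\frac1{10}$ of $0$, and $L=|x|$. Then \eqref{eq:mms} yields $G(x)=o(1/|x|)$.\qed

\end{document}
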